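\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[textwidth=16.5cm, textheight=25cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage[shortlabels]{enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\mm}{\mathfrak{m}}
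\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cY}{\mathcal{Y}}

\begin{document}
\title{The number of components of Hilbert schemes of points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fix $n\geq 4$. We prove that the Hilbert scheme of $d$ points on the complex affine $n$-space has $\exp\Theta(d^{2-2/n})$ irreducible components. For the upper bound we show that, after adding points, all components pass through one small power of the maximal ideal. For the lower bound we convert solutions of a Schubert problem into elementary components. We also prove Jelisiejew's conjecture on truncations with trivial negative tangents, over every field.
\end{abstract}
{\small \textbf{MSC classes:} 14C05, 13D10, 14N15}

\section{Introduction}

The Hilbert scheme $\Hilb_d(\Aff^n)$ is irreducible for $n\leq 2$ by~\cite{Fog} and reducible for $n\geq3$ and large $d$ by~\cite{Iar72}. In the second case its dimension has order $d^{2-2/n}$, by a theorem of Brian\c{c}on and Iarrobino~\cite{BI}. Its components are assembled from the \emph{elementary} ones, whose members are supported at one point~\cite{Iar73}. Jelisiejew~\cite{Jel19} showed how to recognize an elementary component from a single tangent space and found infinitely many on $\Aff^4$. More examples followed, see Remark~\ref{rem:previous}. They leave open the most basic quantitative question.

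\begin{question}
How many irreducible components does $\Hilb_d(\Aff^n)$ have?
\end{question}

We work over $\CC$ and denote this number by $N_n(d)$. Our main result determines the order of its logarithm for every $n\geq4$.

\begin{theorem}[Corollaries~\ref{cor:upper} and~\ref{cor:lower}]\label{thm:main}
For every $n\geq4$ there are constants $c_1,c_2>0$ such that for all large $d$
\[
\exp\left(c_1d^{2-2/n}\right)\leq N_n(d)\leq \exp\left(c_2d^{2-2/n}\right).
\]
The same bounds hold for the number of elementary components of degree at most $d$. The upper bound holds also for $n=3$.
\end{theorem}

Thus $\log N_n(d)$ is comparable to $\dim\Hilb_d(\Aff^n)$. Already on $\Aff^4$ the number of components is superexponential in $d$, so it is far larger than the number of Hilbert functions or of monomial ideals.

The upper bound comes from a property shared by all components. Let $\mm$ be the ideal of the origin.

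\begin{theorem}\label{thm:regularity}
Let $n\geq2$. Every irreducible component of $\Hilb_d(\Aff^n)$ contains a monomial ideal $J$ such that $\mm^{2\mu}\subset J\subset\mm^{\mu}$ for some $\mu$. Hence a general member of the component imposes independent conditions on polynomials of degree less than $k=\lfloor 2(n!\,d)^{1/n}\rfloor$.
\end{theorem}

It follows that every component, after adding points, passes through $[\mm^k]$. For $n\geq 3$ the Hilbert scheme near this point is a cone cut out by quadrics in $O(d^{2-2/n})$ variables, and B\'ezout's inequality applies.

For the lower bound, split the variables into two groups with at least two members each. This makes the polynomial ring bigraded. We call a finite-dimensional bigraded module \emph{short} if it is concentrated in bidegrees $\{0,1,2\}^2$. The next theorem places short modules inside elementary components. The important point is the colength, which has the smallest order allowed by the upper bound.

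\begin{theorem}\label{thm:embedding}
Let $n\geq 4$. There is an $\varepsilon>0$ with the following property. For all large $m$, one can assign to each short module $M$ with $\dim M\leq\varepsilon m^{n-1}$ a homogeneous ideal $I_M$ of colength $O(m^n)$, so that
\begin{enumerate}[(1)]
\item the ideal $I_M$ has trivial negative tangents, so every component through it is elementary;
\item for each component $\cZ$ of the Hilbert scheme, the modules $M$ with $[I_M]\in\cZ$ occur in at most two flat families of short modules with irreducible bases.
\end{enumerate}
\end{theorem}

We apply it to modules built from configurations of a bounded number of subspaces. Using the transversality theorem of Mukhin, Tarasov and Varchenko~\cite{MTV}, we find $2^{a^2}$ rigid configurations in a space of dimension $O(a)$.

A variant of our tangent space computation settles~\cite[Conjecture~1.6]{Jel19}. The regularity hypothesis made there turns out to be unnecessary.

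\begin{theorem}\label{thm:conjecture}
Let $S$ be a polynomial ring over any field, $I\subsetneq S$ a homogeneous ideal and $r\geq 2$. There is a polynomial ring $T=S[y_1,\ldots,y_t]$ and a subspace $L\subset T_r$ such that $IT+L+T_{\geq r+1}$ has trivial negative tangents.
\end{theorem}

We do not prove a matching lower bound for $n=3$, because our construction needs two groups of at least two variables. The smallest degree in which $\Hilb_d(\Aff^3)$ is reducible, asked for in~\cite[Question~1.7]{Jel19}, is not addressed here either.

Section~\ref{sec:prelims} recalls what we need from~\cite{Jel19} and Section~\ref{sec:upper} proves the upper bound. We construct the ideals $I_M$ in Section~\ref{sec:stairs} and study their deformations in Section~\ref{sec:deform}. Section~\ref{sec:config} gives the lower bound. Section~\ref{sec:trunc} proves Theorem~\ref{thm:conjecture} and can be read independently.

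\section{Preliminaries}\label{sec:prelims}

Until Section~\ref{sec:trunc}, the field is $\CC$ and $S$ is the standard graded polynomial ring in $n$ variables. Implied constants depend only on $n$. The fixed locus $\Hilb^{\Gm}$ parameterizes homogeneous ideals of finite colength, and its tangent space at $[I]$ is $\Hom(I,S/I)_0$, see~\cite{HS}.

Each derivation of $S$ induces a homomorphism $I\to S/I$. A homogeneous ideal $I$ of finite colength has \emph{trivial negative tangents} if $\Hom(I,S/I)_{<0}$ is spanned by the partial derivatives.

\begin{proposition}\label{prop:BB}
Let $\cZ$ be a component of $\Hilb_d(\Aff^n)$ that contains a homogeneous ideal with trivial negative tangents. Then $\cZ$ is elementary, and all such ideals in $\cZ$ lie on a single irreducible component of $\Hilb^{\Gm}$.
\end{proposition}
\begin{proof}
We use~\cite[Lemma~4.3, Theorem~4.5, \S5]{Jel19}. There is a scheme $\Hilb^+$, whose points are the subschemes supported at the origin, with a retraction $\pi\colon\Hilb^+\to\Hilb^{\Gm}$. Translation gives a universally injective map $\theta\colon\Hilb^+\times\Aff^n\to\Hilb_d(\Aff^n)$. If $I$ has trivial negative tangents, then $\theta$ is an open immersion near $([I],0)$. So $\cZ$ is elementary and its generic point has a unique preimage $(\zeta,v)$. This preimage specializes to $([I],0)$ for every ideal $I$ as in the statement. Hence all these ideals lie in the closure of $\pi(\zeta)$.
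\end{proof}

Near a disjoint union of subschemes, the Hilbert scheme is \'etale-locally a product. Therefore adding a disjoint reduced point maps the components of $\Hilb_d(\Aff^n)$ injectively to those of $\Hilb_{d+1}(\Aff^n)$.

\section{Regularity}\label{sec:upper}

In this section $S=\CC[x_1,\ldots,x_n]$. We follow the proof that generic initial ideals are Borel-fixed~\cite{Gal}, but allow one nonlinear change of coordinates.

\begin{proof}[Proof of Theorem~\ref{thm:regularity}]
Give the variables rationally independent weights $w_1>\cdots>w_n>w_1/2$. For an ideal $I$ of finite colength, the monomials outside its initial ideal form the monomial basis of $S/I$ of least total weight. A component $\cZ$ is closed and torus-invariant, so it contains the initial ideals of its members. Choose a monomial ideal $J$ in $\cZ$ whose set $B$ of standard monomials has the least total weight.

Let $g$ be one of the automorphisms $x_j\mapsto x_j+x_i$, where $i<j$, or $x_1\mapsto x_1+x_n^2$. It lies in a one-parameter additive group, so it preserves $\cZ$. It sends each monomial to itself plus monomials of larger weight. Thus $g(B)$ is a basis of $S/J$, unitriangular with respect to $B$.

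We claim that $g(J)\subset J$. Suppose that $u\in J$ is a monomial with $g(u)\notin J$. Modulo $J$, the element $g(u)$ is a nonzero combination of those $g(b)$, $b\in B$, for which $b$ is heavier than $u$. Exchange for $u$ one $b$ that occurs in it. The result is a monomial basis of $S/g^{-1}(J)$ lighter than $B$. The initial ideal of $g^{-1}(J)$ then contradicts the choice of $J$.

Let $\mu$ be the least degree of an element of $J$. The linear substitutions show that $J$ is strongly stable, so $x_1^\mu\in J$. The nonlinear one gives $x_n^{2\mu}\in J$, and strong stability gives $\mm^{2\mu}\subset J$. Since $d\geq\dim S/\mm^\mu\geq\mu^n/n!$, we have $2\mu\leq k$. So $S_{<k}\to S/J$ is surjective, which is an open condition on $\cZ$.
\end{proof}

\begin{lemma}\label{lem:cone}
Let $n\geq3$. The open subscheme $\mathcal U_k$ of the Hilbert scheme where $S=I\oplus S_{<k}$ is cut out by quadrics in an affine space of dimension at most $\dim S_k\cdot\dim S_{k-1}$.
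\end{lemma}
\begin{proof}
The scheme $\mathcal U_k$ is affine. Its coordinates are the coefficients that express the monomials of degree $k$ through those of lower degree. Hence it is a positively graded cone with vertex $[\mm^k]$. Its minimal generators are dual to $\Hom(\mm^k,S/\mm^k)$. Its minimal equations are dual to a graded subspace of the obstruction space $\Ext^1(\mm^k,S/\mm^k)$.

Let $G_\bullet$ be the minimal resolution of $\mm^k$, so that $G_i$ is generated in degree $k+i$. For $j>i$ we have $\Hom(G_i,S/\mm^k)_{-j}=\Hom(G_i,S)_{-j}$. Since $n\geq3$, we have $\Hom(\mm^k,S)=S$ and $\Ext^1(\mm^k,S)=0$. So the tangent space vanishes in degrees $\leq-2$ and the obstruction space vanishes in degrees $\leq-3$. Thus all generators have degree one and all equations have degree two.
\end{proof}

\begin{corollary}\label{cor:upper}
For $n\geq3$ we have $\log N_n(d)=O(d^{2-2/n})$.
\end{corollary}
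\begin{proof}
Take $k$ from Theorem~\ref{thm:regularity}. Add general points to a general member of a component until its degree is $\dim S_{<k}$. Each point imposes a new condition on $S_{<k}$, so the union lies in $\mathcal U_k$. Hence $N_n(d)$ is at most the number of components of $\mathcal U_k$. By B\'ezout's inequality~\cite{Hei}, a subset of $\Aff^N$ defined by quadrics has at most $2^N$ components. By Lemma~\ref{lem:cone} we may take $N=O(k^{2n-2})=O(d^{2-2/n})$.
\end{proof}

\section{Staircases}\label{sec:stairs}

From now on $S=\CC[x_1,\ldots,x_p,y_1,\ldots,y_q]$, where $p,q\geq2$ and $p+q=n$. We write $\mm_x$ and $\mm_y$ for the ideals of the two groups of variables. The ideal $I_M$ has three parts: a monomial staircase, some ``pins'' that stop the staircase from deforming, and a syzygy module of $M$.

Fix the constants $C=3n$, $D=2C+2$ and $e=2D$. For large $m$ put
\[
(a_j,b_j)=\big((m+j)e,\ (2m-j)e\big)\quad\text{for } 0\leq j\leq m,\qquad \sigma=a_j+b_j=3me.
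\]
Let $K$ be the ideal spanned by the monomials whose bidegree is not bounded by any $(a_j,b_j)$. Its minimal generators are all the monomials of bidegrees
\[
(0,b_0+1),\qquad (a_j+1,b_{j+1}+1)\ \text{ for } 0\leq j<m,\qquad (a_m+1,0).
\]
They have degree at most $\sigma-e+2$.

A monomial outside $K$ of degree greater than $\sigma-e$ has bidegree bounded by exactly one $(a_j,b_j)$. We call the difference its \emph{depth}. The module $(S/K)_{>\sigma-e}$ is graded by depth. Multiplication by $x_i$ lowers the first coordinate of the depth by one, and gives zero if that coordinate is zero. The same holds for $y_i$ and the second coordinate.

Fix a prime $\ell>(2e+1)^n$. We say that a monomial with exponents $u_1,\ldots,u_n$ is \emph{marked} if it lies outside $K$, has degree at least $\sigma-D$ and satisfies $\sum_i(2e+1)^{i-1}u_i\equiv0 \bmod \ell$. The congruence holds for every $\ell$-th term of a progression with ratio $x_1/x_2$ or $y_1/y_2$. So for each depth of sum at most $D$, the number of marked monomials has order $m^{n-1}$.

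\begin{lemma}\label{lem:marked}
Let $F\subset S/K$ be generated by a set of marked monomials. Then $F$ is the direct sum of the cyclic modules they generate. If $u$ is a monomial such that $x_1u$ and $x_2u$ are nonzero elements of $F$, then $u\in F$. The same holds for $y_1,y_2$.
\end{lemma}
\begin{proof}
If two marked monomials divide a monomial of degree at most $\sigma+1$, then their exponents differ by at most $D+1\leq e$. The congruence forces them to be equal. This proves the first claim. Applied to $x_1x_2u$, it shows that one generator divides both $x_1u$ and $x_2u$, hence divides $u$.
\end{proof}

A \emph{column} is an $x$-monomial whose degree is one of the $a_j$.

\begin{lemma}\label{lem:pins}
For each column $v$, of degree $a_j$, one can choose distinct $y$-monomials $w_{v,0},\ldots,w_{v,2n^2}$ of degree $b_j-D$ so that all $vw_{v,l}$ are marked and the following holds. For all columns $v\neq v'$ and every $y$-monomial $h$, there are fewer than $2n$ indices $l$ such that $hw_{v,l}$ is divisible by some $w_{v',l'}$ with a quotient of degree at most one.
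\end{lemma}
\begin{proof}
For each $v$, divide the monomials $w$ of degree $b_j-D$ with $vw$ marked into $2n^2+1$ nearly equal sets. Their sizes are at least a constant times $m$. Choose $w_{v,l}$ from the $l$-th set, uniformly and independently. Fix $v,v',h$ and condition on the choices for $v'$. Each index $l$ is then bad with probability $O(1/m)$, independently of the others. So the condition fails for this triple with probability $O(m^{-2n})$. Only $h$ of degree $O(m)$ matter, so there are $O(m^{2p+q})=O(m^{2n-2})$ triples.
\end{proof}

We call the monomials $vw_{v,l}$ \emph{pins}. They have depth $(0,D)$. Let $U_x$ be spanned by the pins with $l\geq1$ and by the single form
\[
s_x=\sum_{v}vw_{v,0},
\]
where $v$ runs over all columns. Exchanging the roles of $x$ and $y$, we obtain pins of depth $(D,0)$, a form $s_y$ and a space $U_y$. Put $I^{\mathrm{pin}}=K+(U_x)+(U_y)$.

Let $M$ be a short module. Take its standard presentation
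\[
0\to E\to P_1\to P_0\to M\to 0,\qquad P_0=M\otimes_{\CC} S,\quad P_1=M\otimes_{\CC} S_1\otimes_{\CC} S,
\]
where $E$ is the kernel. The free module $P_1$ has $n\dim M$ generators, of bidegrees at most $(3,3)$. Send them to distinct marked monomials, a generator of bidegree $\delta$ going to a monomial of depth $(C,C)-\delta$. This is possible when $\dim M\leq\varepsilon m^{n-1}$ for a small constant $\varepsilon$. The resulting map $P_1\to S/K$ is injective in bidegrees at most $(C,C)$ and zero in all others. Define $I=I_M$ by
\[
I/K=I^{\mathrm{pin}}/K+(\text{image of }E),
\]
and put $A=S/I$. The ideal $I$ contains $\mm^{\sigma+1}$, so its colength is $O(m^n)$. The module $I/K$ is graded by depth. The ideal $I$ agrees with $K$ in degrees below $\sigma-D$ and with $I^{\mathrm{pin}}$ in degrees below $\sigma-D+2$.

\begin{lemma}\label{lem:level}
The socle of $A$ lies in degree $\sigma$. We have $\Hom(I/K,A)_{<0}=0$, and every element of $\Hom(I/K,A)_0$ preserves depth.
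\end{lemma}
\begin{proof}
Let $F\supset I/K$ be generated by all marked monomials used above. Take a form $f\in S/K$ of degree below $\sigma$ with $\mm f\subset I/K$. Each monomial of $f$ stays nonzero after multiplication by all $x_i$ or by all $y_i$, so it lies in $F$ by Lemma~\ref{lem:marked}.

The quotient $F/(I/K)$ is a direct sum of cyclic modules isomorphic to those generated by pins, and of the truncation of $P_1/E$ to bidegrees at most $(C,C)$. Since $P_1/E\subset P_0$ is torsion-free, each summand has its socle in depth $(0,0)$. Hence $f\in I/K$, which proves the first claim.

An element $g\in I/K$ of depth $(d_1,d_2)$ is annihilated by $\mm_x^{d_1+1}+\mm_y^{d_2+1}$, and so is its image under any homomorphism. By the first claim, a nonzero form in $A$ annihilated by this ideal has degree at least $\sigma-d_1-d_2=\deg g$, and all its components have depth at most $(d_1,d_2)$. The other two claims follow.
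\end{proof}

Put $I^\flat=I+\mm^{\sigma-D+2}=I^{\mathrm{pin}}+\mm^{\sigma-D+2}$.

\begin{proposition}\label{prop:pins}
Every homogeneous homomorphism $\varphi\colon I^{\mathrm{pin}}\to S/I^\flat$ of degree at most zero agrees on $K$ with a derivation of $S$ of the same degree.
\end{proposition}
\begin{proof}
Let $K^-\subset I^{\mathrm{pin}}$ be generated by $K$ and the pins with $l\geq1$. Let $K^+\supset I^\flat$ be generated by $K$, all pins and $\mm^{\sigma-D+2}$. The induced map $K^-\to S/K^+$ determines $\varphi$ on the generators of $K$. Both ideals are monomial, so this map is a sum of homomorphisms $u\mapsto c(u)\,u\alpha$, one for each Laurent monomial $\alpha$ of degree $\deg\varphi$.

Fix $\alpha$. We put $c(u)=0$ if $u\alpha$ has a negative exponent, and leave $c(u)$ undefined if $u\alpha\in K^+$. For a monomial $u\in K^-$ and a variable $z$, linearity gives
\begin{equation}\label{eq:move}
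c(zu)=c(u)\quad\text{whenever } zu\alpha\notin K^+.
\end{equation}
Suppose that $c(u)\neq0$ for a generator $u$ of $K$.

\emph{Step 1: the bidegree of $\alpha$.} The monomial $u\alpha$ has degree at most $\sigma-e+2$. So either all $x_iu\alpha$ or all $y_iu\alpha$ lie outside $K$, and then outside $K^+$ by degree. By symmetry assume the latter. By~\eqref{eq:move}, the value $c(u)$ does not change when we replace the $y$-part of $u$ by another monomial of the same degree. We can do so while avoiding any given $y_i$. Hence $\alpha=\beta h$, where $h$ is a $y$-monomial and $\beta$ is a Laurent monomial in $x$.

Since $u\alpha\notin K$ and $\deg\alpha\leq0$, we have $\deg\beta<0$. If the $x_iu\alpha$ were outside $K$, the same argument would make $\beta$ a monomial. Therefore
\begin{equation}\label{eq:wall}
\mm_x\cdot u\alpha\subset K.
\end{equation}
So $u\alpha$ has bidegree $(a_i,b)$ for some $i$, with $b>b_{i+1}$ if $i<m$. The $x$-degree of $u$ is $a_j+1$ for some $j\geq i$. If $j<m$, then $b=b_{j+1}+1+\deg h$, whence $\deg h\geq a_j-a_i$. If $j=m$, then $\deg u\alpha\leq 2me+1\leq\sigma-e$, whence $i=m$. In both cases $\deg\alpha\in\{-1,0\}$.

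\emph{Step 2: the monomial pins.} On the generators of $K$ of $x$-degree $a_j+1$, the function $c$ depends only on the $x$-part. We view it as a function on $x$-monomials of degree $a_j+1$. Let $v$ be a column of degree $a_j$ and let $g=vw_{v,l}$ with $l\geq 1$. Then $x_kg$ is a multiple of a generator with $x$-part $x_kv$.

If $x_kg\alpha$ is a monomial, it has depth $(0,D)$ or $(0,D-1)$. It lies in $K^+$ only if $hw_{v,l}$ is divisible by some $w_{v',l'}$ with a quotient of degree at most one, where $v'=x_kv\beta$. By Lemma~\ref{lem:pins}, each $k$ with $x_k\beta\neq1$ excludes fewer than $2n$ of the $2n^2$ indices $l$. Choose an index that is not excluded. Then~\eqref{eq:move} gives
\begin{equation}\label{eq:column}
c(x_kv)=c(g)\quad\text{for all $k$ with } x_k\beta\neq1.
\end{equation}

Suppose that $\beta$ is not the inverse of a variable. Then~\eqref{eq:column}, applied to all $v$, shows that $c$ is constant. But $\beta$ has a negative exponent, so $c$ vanishes somewhere. This contradicts $c(u)\neq 0$. Hence $\beta=x_k^{-1}$ for some $k$, and by~\eqref{eq:column} the function $c$ depends only on the exponent of $x_k$.

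\emph{Step 3: the forms $s_x$ and $s_y$.} Write $\deg_k$ for the exponent of $x_k$. Summing over $\alpha$, we find that for a generator $u$ of $x$-degree $a_j+1$
\[
\varphi(u)=\sum_k h_k(j,\deg_k u)\,\frac{u}{x_k}+\varphi'(u).
\]
Here $h_k(j,t)$ is a form in $y$ of degree $\deg\varphi+1$, and $h_k(j,0)=0$. The term $\varphi'(u)$ has the analogous shape with $x$ and $y$ exchanged, and is annihilated by $\mm_y$ by the mirror image of~\eqref{eq:wall}. On generators of $x$-degree zero only $\varphi'$ appears.

For $g=vw_{v,0}$ with $\deg v=a_j$ put
\[
\Phi(g)=\sum_k h_k(j,\deg_k v)\frac{g}{x_k},\qquad \Delta_k(g)=h_k(j,\deg_kv+1)-h_k(j,\deg_kv).
\]
The monomial $x_kg$ is a generator of $K$ times a nonconstant $y$-monomial. Hence $\varphi(x_kg)=x_k\Phi(g)+\Delta_k(g)g$. Summing over the columns, we get
\[
x_k\Big(\varphi(s_x)-\sum_g\Phi(g)\Big)=\sum_g\Delta_k(g)\,g\quad\text{in } S/I^\flat .
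\]
The right side has depth $(0,D')$, where $D'=D-1-\deg\varphi$. Let $f\in S/K$ lift the component of depth $(1,D')$ of the element in parentheses. Then $x_1f$ and $x_2f$ lie in the submodule generated by the pins. By Lemma~\ref{lem:marked} so does $f$. This submodule is zero in depth $(1,D')$, so $f=0$.

Thus $\sum_g\Delta_k(g)g\in I^\flat$. By the direct sum decomposition in Lemma~\ref{lem:marked}, it is a multiple of $s_x$. So $\Delta_k(g)=\lambda_k$ does not depend on $g$, and $h_k(j,t)=t\lambda_k$. This says that $\varphi-\varphi'=\sum_k\lambda_k\partial/\partial x_k$ on the generators of $K$. The same argument with $s_y$ applies to $\varphi'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:embedding}(1)]
Take $\varphi\in\Hom(I,A)_{<0}$. The generators of $K$ lie in degrees where $A$ and $S/I^\flat$ agree. By Proposition~\ref{prop:pins}, after subtracting partial derivatives we have $\varphi(K)=0$. Then $\varphi=0$ by Lemma~\ref{lem:level}. The components through $[I]$ are elementary by Proposition~\ref{prop:BB}.
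\end{proof}

\section{Homogeneous deformations}\label{sec:deform}

We now recover a short module from a homogeneous ideal near $I=I_M$.

\begin{lemma}\label{lem:orbit}
Every ideal in a neighbourhood of $[I]$ in $\Hilb^{\Gm}$ agrees in degrees below $\sigma-D$ with a $\GL_n$-translate of $K$.
\end{lemma}
\begin{proof}
Truncation is a morphism, so it is enough to prove this for $I^\flat$. Let $U_x$ and $U_y$ vary in the Grassmannians of subspaces of the parts of $S/K$ of depths $(0,D)$ and $(D,0)$. The multiplication maps on $U_x\otimes\langle y_1,\ldots,y_q\rangle$ and $U_y\otimes\langle x_1,\ldots,x_p\rangle$ are injective for our choice, hence on an open set $\mathcal G$. On this set the ideals $K+(U_x)+(U_y)+\mm^{\sigma-D+2}$ have constant Hilbert function. We obtain a morphism $\GL_n\times\mathcal G\to\Hilb^{\Gm}$.

Its tangent map onto $\Hom(I^\flat,S/I^\flat)_0$ is surjective. Indeed, by Proposition~\ref{prop:pins} we may assume that a tangent vector $\varphi$ vanishes on $K$. Then $\varphi(U_x)$ is annihilated by $\mm_x$ in $A$, so it has depth $(0,D)$ by the first claim of Lemma~\ref{lem:level}. Similarly $\varphi(U_y)$ has depth $(D,0)$. Hence $\varphi$ is tangent to $\mathcal G$.

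A morphism with smooth source and surjective tangent map at a point is smooth there~\cite[17.11.1]{EGA}. So the image contains a neighbourhood of $[I^\flat]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:embedding}(2)]
By Proposition~\ref{prop:BB}, all $[I_M]\in\cZ$ lie on one irreducible component $\cY$ of $\Hilb^{\Gm}$. It is stable under $\GL_n$. Let $\cY'\subset\cY$ consist of the ideals that agree with $K$ in degrees below $\sigma-D$. By Lemma~\ref{lem:orbit}, a dense open subset of $\cY$ is a homogeneous bundle with fiber $\cY'$ over the orbit of $K$. So the stabilizer of $K$ permutes the components of $\cY'$ transitively.

The lowest degree part of $K$ is $\CC[x]_{2me+1}\oplus\CC[y]_{2me+1}$. The powers of linear forms in it determine the unordered pair of spaces $\langle x_i\rangle$, $\langle y_i\rangle$. Hence the stabilizer contains $\GL_p\times\GL_q$ with index at most two, and $\cY'$ has at most two irreducible components. Let $\cY''$ be one of them, containing some $[I_M]$.

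The depth grading gives an action of $\Gm^2$ on the scheme of graded submodules of $(S/K)_{\geq\sigma-D}$. This action fixes $I_M/K$ and, by Lemma~\ref{lem:level}, its tangent space. So it fixes a neighbourhood pointwise. Therefore $I'/K$ is graded by depth for all $[I']\in\cY''$.

For $\delta\in\{0,\ldots,C-1\}^2$ let $E'_\delta$ be the part of $I'/K$ of depth $(C,C)-\delta$. These spaces form vector bundles on $\cY''$. The pins do not contribute to such depths, so at each point $[I_M]$ we get the spaces $E_\delta$ of the syzygy module of $M$.

Let $H^i(-)$ denote Koszul cohomology with respect to the cubes of all variables. In a bidegree $\delta\in\{0,1,2\}^2$ the Koszul complex involves only bidegrees with coordinates at most $2+3(n-2)<C$. So $H^i(E')_\delta$ is the cohomology of a complex of vector bundles on $\cY''$.

We compute it at $[I_M]$. Free modules have $H^i=0$ for $i<n$, and $n\geq4$. Hence $H^i(E)\simeq H^{i-2}(M)$ for $i\leq3$. Since $M$ is short, for $\delta\in\{0,1,2\}^2$ we obtain
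\[
H^1(E)_\delta=0,\qquad H^2(E)_\delta\simeq M_\delta,\qquad H^3(E)_\delta=0,
\]
compatibly with multiplication by the variables. On the open subset of $\cY''$ where $H^1(E')_\delta$ and $H^3(E')_\delta$ vanish, the adjacent differentials have constant rank. There the spaces $H^2(E')_\delta$ form a flat family of short modules. This open set is irreducible and contains every $[I_M]\in\cY''$, with fiber $M$.
\end{proof}

\section{Configurations}\label{sec:config}

A \emph{configuration} is a vector space $Q$ with subspaces $L_1,\ldots,L_s$. For a nonempty $v\subset\{1,\ldots,s\}$ put $L_v=\sum_{u\in v}L_u$. The \emph{rank function} is $v\mapsto\dim L_v$. It determines all inclusions between the $L_u$ and all relations $L_u=L_{u'}+L_{u''}$ or $L_u=L_{u'}\cap L_{u''}$. A configuration is \emph{rigid} if it is isomorphic to every configuration in $Q$ with the same rank function that is close enough to it in the Euclidean topology.

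Let $V=\CC[z]_{<42a}$. For $t=1,\ldots,80$ let $V_t\subset V$ consist of the multiples of $(z-t)^{2a}$.

\begin{lemma}\label{lem:schubert}
The set of $U\in\Gr(2a,V)$ with $\dim (U\cap V_t)\geq a$ for all $t$ is finite and has at least $2^{a^2}$ elements.
\end{lemma}
\begin{proof}
Each condition defines the Schubert variety of the square partition $(a^a)$, for the flag given by orders of vanishing at $t$. The codimensions add up to $80a^2=\dim\Gr(2a,V)$. By~\cite{MTV}, Schubert varieties of complementary codimensions, taken for such flags at distinct real points, meet transversally. So the set is finite and its cardinality is the intersection number.

Let $W$ be the representation of $\GL_{2a}$ with highest weight $(a^a)$. The intersection number is $\dim(W^{\otimes80})^{\SL_{2a}}$. As $W$ is self-dual for $\SL_{2a}$, this equals $\sum m_\nu^2$, where $W^{\otimes40}=\bigoplus W_\nu^{\oplus m_\nu}$. The formulas of Weyl and Cauchy give
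\[
\dim W=\prod_{i\leq a<j\leq2a}\frac{a+j-i}{j-i}\geq\Big(\frac32\Big)^{a^2},\qquad
\sum_{|\nu|=40a^2}\dim W_\nu\leq\dim\Sym^{40a^2}\CC^{4a^2}\leq\binom{44a^2}{4a^2}\leq30^{4a^2}.
\]
Hence some $m_\nu$ is at least $\big((3/2)^{40}/30^4\big)^{a^2}\geq2^{a^2}$.
\end{proof}

\begin{proposition}\label{prop:rigid}
There is a constant $s$ such that for every $a$ the space $V^{3}$ contains $2^{a^2}$ pairwise non-isomorphic rigid configurations of $s$ subspaces.
\end{proposition}
\begin{proof}
We use von Staudt's constructions, in the operator form of von Neumann~\cite{vN}. For operators $X,Y,Z$ on $V$ write $[X,Y,Z]=\{(Xf,Yf,Zf)\ |\ f\in V\}$. The \emph{frame} consists of the three summands $Q_1,Q_2,Q_3$ of $V^3$ and the subspaces $[1,1,0]$, $[1,0,1]$. We have
\begin{align*}
[0,1,-Y]&=([1,1,0]+[1,0,Y])\cap(Q_2+Q_3),\\
[1,0,YX]&=([1,X,0]+[0,1,-Y])\cap(Q_1+Q_3),\\
[1,X,Y]&=([1,X,0]+Q_3)\cap([1,0,Y]+Q_2),\\
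[1,X+Y,0]&=([1,X,Y]+[0,1,-1])\cap(Q_1+Q_2).
\end{align*}
So the graphs of $X+Y$ and $YX$ are obtained from the frame and the graphs of $X$ and $Y$ by sums and intersections. For $F\subset Q_1$ we also have $0\oplus XF\oplus0=\big(((F+Q_2)\cap[1,X,0])+Q_1\big)\cap Q_2$.

With $N=42a-1$, the operators $\mathsf e=Nz-z^2\partial_z$, $\mathsf h=2z\partial_z-N$ and $\mathsf f=\partial_z$ make $V$ an irreducible representation of $\mathfrak{sl}_2$. The operator
\[
X_t=\mathsf e+t\mathsf h-t^2\mathsf f=N(z-t)-(z-t)^2\partial_z
\]
is nilpotent with a single Jordan block. So $V_t$ is its only invariant subspace of dimension $40a$.

Take $U$ from Lemma~\ref{lem:schubert}. Form a configuration from the frame, the graphs of $\mathsf e,\mathsf f,\mathsf h,X_t$, and the subspaces $V_t,U\subset Q_1$. Add all sums and intersections needed to express the $\mathfrak{sl}_2$-relations, the definition of $X_t$ and the inclusions $X_tV_t\subset V_t$. (Move terms across each equation so that no subtraction occurs.) The number $s$ of subspaces does not depend on $a$.

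Consider a nearby configuration with the same rank function. After a small change of coordinates its frame is the standard one. Its operators then satisfy the same relations. Representations of $\mathfrak{sl}_2$ are rigid, so after another small change the operators are the given ones. This fixes the subspaces $V_t$, and then $U$ is fixed by finiteness. Hence the configuration is rigid. Finally, an isomorphism between two of our configurations comes from an automorphism of $V$ commuting with $\mathfrak{sl}_2$. It is a scalar, so it preserves $U$.
\end{proof}

We turn a configuration $\gamma=(Q,L_1,\ldots,L_s)$ into a short module $M(\gamma)$. For $i,j\in\{0,1\}$ put
\[
M_{ij}=\bigoplus_{(u,v):\,u\in v}L_u,\qquad M_{i2}=\bigoplus_uL_u,\qquad M_{2j}=\bigoplus_vL_v,\qquad M_{22}=Q.
\]
The variable $x_1$ acts as the identity $M_{0j}\to M_{1j}$ and as summation over $u$ from $M_{1j}$ to $M_{2j}$, for $j=0,1,2$. The variable $y_1$ acts in the same way on the second index, summing over $v$. Choose distinct scalars $\xi_u$ and distinct scalars $\eta_v$. Let $x_2$ act as $\xi_ux_1$ on summands with index $u$, and $y_2$ as $\eta_vy_1$ on summands with index $v$. All other variables act by zero. These operators commute.

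\begin{lemma}\label{lem:family}
Let $\gamma_1,\ldots,\gamma_N$ be pairwise non-isomorphic rigid configurations of $s$ subspaces. Suppose that all $M(\gamma_i)$ occur in a flat family of short modules of dimension $\delta$ with irreducible base. Then $N\leq s^{\delta}$.
\end{lemma}
\begin{proof}
Restrict to the open set of members $M'$ for which all maps $x_1\colon M'_{0j}\to M'_{1j}$ and $y_1\colon M'_{i0}\to M'_{i1}$ are bijective. The operator $\xi=x_1^{-1}x_2$ acts on the spaces $M'_{0j}$ and commutes with $y_1$. The operator $\eta=y_1^{-1}y_2$ acts on the spaces $M'_{i0}$ and commutes with $x_1$. They commute with each other on $M'_{00}$.

A \emph{labelling} of $M'$ assigns an index $u$ to each eigenvalue of $\xi$ on $M'_{02}$. It gives a decomposition $M'_{02}=\bigoplus R_u$ into sums of generalized eigenspaces, and thus a configuration of subspaces $L'_u=x_1^2R_u$ of $M'_{22}$. There are at most $s^\delta$ labellings.

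Suppose that $M'$ is close to $M(\gamma)$, where $\gamma$ is one of the $\gamma_i$. Group the eigenvalues of $\xi$ and $\eta$ by the nearest $\xi_u$ and $\eta_v$. This gives a labelling and decompositions $M'_{20}=\bigoplus C_v$ and $M'_{00}=\bigoplus Q_{uv}$, all varying continuously. For $u\in v$ the map $y_1^2\colon Q_{uv}\to R_u$ is bijective, because it is so for $M(\gamma)$. Hence
\[
L'_u=y_1^2x_1^2Q_{uv}\subset y_1^2C_v,\quad\text{so}\quad\dim L'_v\leq\dim C_v=\dim L_v.
\]
By semicontinuity, equality holds. By rigidity, the configuration $(L'_u)$ is isomorphic to $\gamma$.

The members that have a labelling with configuration isomorphic to $\gamma_i$ form a constructible set. We showed that it contains a nonempty Euclidean open set, so it contains a dense Zariski open set. A general member belongs to all $N$ of these sets, so it has at least $N$ labellings.
\end{proof}

\begin{corollary}\label{cor:lower}
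Let $n\geq4$. There is a $c_1>0$ such that for all large $d$ there are at least $\exp(c_1d^{2-2/n})$ elementary components of degree at most $d$. The number $N_n(d)$ is at least as large.
\end{corollary}
\begin{proof}
Choose $m$ of order $d^{1/n}$ so that all ideals $I_M$ have colength at most $d$. The configurations of Proposition~\ref{prop:rigid} give short modules of dimension $O(a)$. So Theorem~\ref{thm:embedding} applies to them for some $a$ of order $m^{n-1}$. By that theorem and Lemma~\ref{lem:family}, one component contains $I_{M(\gamma)}$ for at most $2s^{O(a)}$ of the $2^{a^2}$ configurations $\gamma$. We get $2^{a^2-O(a)}$ elementary components, and $a^2$ has order $d^{2-2/n}$. Adding disjoint points turns them into distinct components of $\Hilb_d(\Aff^n)$.
\end{proof}

\section{Truncations}\label{sec:trunc}

In this section the field is arbitrary. As in Proposition~\ref{prop:pins}, randomly chosen monomials remove most negative tangents and a single sum of monomials removes the rest.

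\begin{proof}[Proof of Theorem~\ref{thm:conjecture}]
We may assume that $S$ has at least one variable. Its variables are denoted by $x$, and $R=S/I$. The letters $u,v,g$ denote monomials in $y_1,\ldots,y_t$, and $\deg_i$ is the exponent of $y_i$.

\emph{Step 1: the construction.} Colour the variables $y_i$ by elements of $\ZZ/r!$, using each colour equally often. A monomial $u$ of degree at most $r$ is \emph{eligible} if its colours add up to $1$. Give each eligible $u$, uniformly and independently, one of the following labels: \emph{dead}, \emph{free}, or an $x$-monomial $f_u$ of degree $r-\deg u$. All other monomials of degree at most $r$ are dead. For large $t$ there is a labelling with this property:
\begin{itemize}
\item[(E)] Given a colour and at most four distinct monomials $g$ of degree below $r$, one can choose a variable $y$ of that colour, outside any given set of $5r$ variables, so that those $yg$ which are eligible have prescribed labels.
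\end{itemize}
Indeed, there are polynomially many requirements in $t$, and each fails with exponentially small probability. We always take $y$ \emph{new}, that is, absent from the monomials under consideration.

Let $L$ be spanned by $s=\sum f_uu$ and by all $fu$ with $u$ dead and $f\in S_{r-\deg u}$. Put $J=IT+L+T_{\geq r+1}$ and $A=T/J$. Then $A_{<r}=R[y]_{<r}$, and elements of $A_r$ have well-defined coefficients in $R$ at free monomials. By (E),
\begin{equation}\label{eq:nosocle}
\text{for $0\neq h\in A_{r-1}$, some $y_ih$ has a nonzero coefficient at a free monomial.}
\end{equation}
In particular, $A$ has no socle in degrees below $r$.

The elements $fu$ with $u$ dead generate $T_{r+1}$. To see this, take $fv$ of degree $r+1$. The claim is clear if $v=1$ or if some $v/y_i$ is dead. Otherwise all $v/y_i$ are eligible. Then all variables of $v$ have one colour $\kappa$, and $(\deg v-1)\kappa=1$ in $\ZZ/r!$. This forces $\deg v=2$ and $\kappa=1$. So $v$ is dead and $\deg f\geq1$, which proves the claim.

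\emph{Step 2: the shape of a tangent.} Let $\varphi\in\Hom(J,A)_{-j}$ with $j\geq1$. For dead $u$ and $f\in S_{r-\deg u}$ write $\varphi(fu)=\sum_vc_{u,v}(f)\,v$ with $c_{u,v}(f)\in R$. Comparing coefficients at $yv$, for a new variable $y$, gives
\begin{align}
c_{u,v}&=c_{uy/y_i,\,vy/y_i}&&\text{if $y_i\mid u$ and $uy/y_i$ is dead},\label{eq:ymove}\\
c_{u,v}(xf)&=x\,c_{uy,vy}(f)&&\text{if $\deg u<r$ and $uy$ is dead},\label{eq:xmove}
\end{align}
provided that $j\geq2$ or $yv$ is free. The right side of~\eqref{eq:ymove} is zero if $y_i\nmid v$. By (E), a suitable $y$ exists, except when $j=1$ and $v=u/y_i$ in~\eqref{eq:ymove}, or $j=1$ and $v=u$ in~\eqref{eq:xmove}.

Both moves preserve $v/u$. Outside the two exceptional cases, we conclude that $c_{u,v}=0$. If $v/u$ has a negative exponent at $y_i$, repeat~\eqref{eq:ymove} until $y_i\nmid v$. If $v/u$ is a monomial, repeat~\eqref{eq:xmove} until $\deg v>r-j$. So only $c_{u,u}$ and $c_{u,u/y_i}$ can be nonzero, and only for $j=1$. For $j\geq 2$ the map $\varphi$ therefore vanishes on $T_{r+1}$. Since $A$ has no socle below degree $r$, it vanishes on $J$ by descending induction on the degree. From now on $j=1$.

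\emph{Step 3: types.} The \emph{type} $\tau(v)$ of an eligible monomial is its multiset of colours, padded with zeros to size $r$. For any $v$ of degree below $r$, let $\tau(v)$ be the type of an eligible monomial $yv$. The two definitions agree when both apply. Both moves preserve $\tau(v)$.

We claim that $c_{u,u}$ depends only on the degree and type of $u$. We also claim that for $\deg u=r$ the scalar $c_{u,u/y_i}$ depends only on $i$, $\tau(u/y_i)$ and $\deg_iu$.

Take two pairs $(u,v)$ and $(u',v')$ with the same data. We use~\eqref{eq:ymove} to replace variables by new ones; in the second case we never remove $y_i$. Since the types agree, at most one move makes the multisets of colours of $v$ and $v'$ equal. Next, replace a variable $y_l$ of $v$ and a variable $y_{l'}$ of $v'$ of the same colour by one common new variable $y$. This requires $yv$ and $yv'$ to be free, and $yu/y_l$ and $yu'/y_{l'}$ to be dead. Property (E) applies, because the sets $\{v,v'\}$ and $\{u/y_l,u'/y_{l'}\}$ are disjoint: compare degrees in the first case and $\deg_i$ in the second. After at most $r$ such moves the pairs coincide, which proves both claims.

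We may therefore write $c_{\tau,\delta}$ for $c_{u,u}$ when $u$ has type $\tau$ and degree $\delta$, with $c_{\tau,r}=0$. We write $\gamma_i(\tau,a)$ for the scalar $c_{y_iv,v}$ when $v$ has degree $r-1$, type $\tau$ and $\deg_iv=a$. By (E), all data that occur for some monomial occur for a dead $u$; here we use that $y_i^r$ is dead. Define $\Phi\colon T_r\to A_{r-1}$ by
\[
\Phi(fu)=c_{\tau(u),\deg u}(f)\,u+\sum_{y_i\mid u}\gamma_i\big(\tau(u/y_i),\deg_iu-1\big)\,f\,\frac u{y_i},
\]
where the first term is omitted if $\deg u=r$. By~\eqref{eq:xmove}, we have $\varphi(fu)=\Phi(fu)$ for all dead $u$.

\emph{Step 4: the form $s$.} Write a monomial $fv\in T_{r+1}$ as a variable times some $f'u$ with $u$ dead, and discard the dead terms of its image. This gives, in $A_r$,
\[
\varphi(fv)=c_{\tau(v),\deg v-1}(f)\,v+\sum_{y_i\mid v}\gamma_i\big(\tau(v/y_i),\deg_iv-1\big)\,f\,\frac v{y_i},
\]
where only the terms with eligible $v$ or $v/y_i$ are kept. Let $u$ be eligible, of type $\tau$ and degree $\delta$, and let $a=\deg_iu$. Put $\gamma_i(\tau,-1)=0$. Subtracting the last two formulas, we obtain in $A_r$
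\begin{align*}
\varphi(y_ifu)-y_i\Phi(fu)&=\big(\gamma_i(\tau,a)-\gamma_i(\tau,a-1)\big)fu,\\
\varphi(xfu)-x\,\Phi(fu)&=\big(c_{\tau,\delta-1}(xf)-x\,c_{\tau,\delta}(f)\big)u.
\end{align*}

Sum these over the terms $f_uu$ of $s$. For each variable $z$, the left side becomes $z(\varphi(s)-\Phi(s))$, while the right side involves no free monomial. By~\eqref{eq:nosocle} we get $\varphi(s)=\Phi(s)$. So the right side vanishes in $A_r$, which means that it equals $\lambda_zs$ in $R[y]$ for a scalar $\lambda_z$.

By (E), the terms of $s$ realize every type and degree of an eligible monomial, with every $x$-monomial $f$. In degree $\delta=r$ they also realize every possible exponent of $y_i$. Comparing coefficients, we get
\[
\gamma_i(\tau,a)-\gamma_i(\tau,a-1)=\lambda_{y_i},\qquad c_{\tau,\delta-1}(xf)=x\,c_{\tau,\delta}(f)+\lambda_xf .
\]
Hence $\gamma_i(\tau,a)=(a+1)\lambda_{y_i}$. Descending induction from $c_{\tau,r}=0$ gives $c_{\tau,\delta}=\sum_x\lambda_x\partial_x$. So $\varphi-\sum_z\lambda_z\partial_z$ vanishes on all $fu$ with $u$ dead. As in Step~2, it is zero.
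\end{proof}

\begin{remark}\label{rem:previous}
We close with earlier work and the origin of the ideas used above. The first nontrivial elementary components are due to Iarrobino and Emsalem~\cite{IE}. Further families appear in~\cite{Sha,Hui,Jel19,SS,GGGL}. We know of no published lower bound for $N_n(d)$, with $n$ fixed, that is even exponential in $d$. B\'ezout's inequality, applied directly to the border basis charts~\cite{KR}, gives the upper bound $\exp O(d^2)$. The scheme $\mathcal U_k$ is one of these charts; for $k=2$ its equations are studied in~\cite{IMP}.

Passing from graded moduli to the Hilbert scheme of points goes back to Erman~\cite{Erm}, who built on Vakil~\cite{Vak}. Jelisiejew~\cite{Jel20} completed this passage on $\Aff^{16}$ and proved non-reducedness. He used his TNT frames in place of the conjecture proved here as Theorem~\ref{thm:conjecture}. The method was adapted in~\cite{FPS} to produce irrational components for $n\geq12$. The idea of tying two groups of variables together by one form is taken from~\cite[Theorem~1.4]{Jel19} and~\cite{Jel20}. Our staircase has many corners rather than one, which is what gives the optimal colength. Recovering a module from the cohomology of its syzygy is in the spirit of Horrocks~\cite{Hor}. The dimension count in Lemma~\ref{lem:schubert} is the usual way of finding large Littlewood--Richardson coefficients. In characteristic zero, the case $I=0$, $r=2$ of Theorem~\ref{thm:conjecture} is contained in~\cite{Sha}.
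\end{remark}

\end{document}
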